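\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\begin{center}
{\bf Word Maps on Finite Linear and Affine Groups: Conjugacy Classes, Entropy, and Random Transvections}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Cycle indices describe the conjugacy class of a uniformly chosen element of a finite linear or affine group. We show that the description remains valid for the value of an arbitrary word at independent random elements, provided that the word is not a proper power and the determinant is taken into account. For fixed $q$, the value of such a word on $SL(n,q)$ is within $O(n^{-1/8})$ of the uniform distribution in total variation. The same holds on determinant cosets in $GL(n,q)$, and there is a corresponding result for the affine group. The proof uses an entropy inequality coming from an ordering of the free group, a comparison of dimensions $n$ and $n-1$, and the random walk generated by transvections.
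\end{abstract}

\begin{center}
Key words: Conjugacy class, word map, affine group, cycle index, entropy.
\end{center}

\section{Introduction} \label{S1}

The conjugacy class of a uniform element of $GL(n,q)$ is well understood through the cycle index of Kung and Stong \cite{K}, \cite{St}. Fulman \cite{F1} extended the theory to the affine group $A(n,q)$ and the parabolic subgroup $P(n,q)$, and found the limiting chances that an element is separable, cyclic, or semisimple. One would like to know how far such results depend on the element being chosen uniformly. For matrices with independent entries, the behavior at a fixed set of irreducible polynomials is studied in \cite{LMN}, \cite{Shen}.

In group theory the natural non-uniform elements are values of words. Let $w$ be an element of a free group of rank $r$, let $g_1,\ldots,g_r$ be independent uniform elements of a finite group, and put $W=w(g_1,\ldots,g_r)$. The word is called almost uniform for a family of groups if the total variation distance from the law of $W$ to the uniform law tends to $0$. Since the law of $W$ is invariant under conjugation, this says that its entire conjugacy class behaves like that of a uniform element.

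A basic problem is to decide which words are almost uniform for large simple groups. Garion and Shalev \cite{GS} treated the commutator, and Larsen and Shalev \cite{LS2} the words $x^ay^b$. Larsen, Shalev and Tiep \cite{LST} treated all products of two non-trivial words in disjoint variables, and gave a geometric criterion in bounded rank. The large rank results exploit the special form of the word through character theory. For a general word there are bounds on the fibers \cite{LS1}. It is also known that statistics of bounded size, such as the number of fixed vectors, have the expected limits when $w$ is not a proper power \cite{EJ}, \cite{EPS}. These statistics do not see the large irreducible factors of the characteristic polynomial.

This paper solves the problem for the special linear groups over a fixed field. The main result (Theorem \ref{main}) is that for every $w \neq 1$ which is not a proper power,
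\[ d_{TV}\bigl(w(g_1,\ldots,g_r),\ \mbox{uniform on } SL(n,q)\bigr) \leq C(w,q)\, n^{-1/8}, \]
where the $g_a$ are independent and uniform in $SL(n,q)$. Proper powers have to be excluded, since they already have the wrong limiting number of fixed vectors \cite{EPS}.

Section \ref{S2} collects facts about words. The main one is the existence of a stacking in the sense of Louder and Wilton \cite{LW} (see also \cite{HW}). The use of stackings with linear or submodular rank functions is related to work of Shomroni \cite{Sho}. The trajectory and first moment arguments of this section follow \cite{LS1}, \cite{EJ}, \cite{EPS}.

Section \ref{S3} is the heart of the paper. If one $g_a$ is multiplied by a transvection, the change in $W$ is governed by a short list of vectors and covectors, which we call probes. We prove that $W$ together with linearly many probes has nearly the largest entropy it could have. The comparison of dimensions $n$ and $n-1$ used there is in the spirit of the cavity method \cite{ASS}.

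Section \ref{S4} converts this into a total variation statement about one pair of probes. It uses the familiar fact that conditioning on many samples makes further samples nearly independent (see \cite{M}). Section \ref{S5} deduces that the law of $W$ is nearly invariant under multiplication by a random transvection, and hence nearly uniform. Section \ref{S6} gives applications to affine groups and to the limits computed from cycle indices.

\section{Words, Trajectories and Invariant Subspaces} \label{S2}

We first fix notation. All constants depend only on $w$ and $q$, and $n$ is large. The symbol $o(1)$ always stands for $O(e^{-cn})$ with $c>0$. Let $V$ and $V^*$ be the spaces of column and row vectors of length $n$ over $F_q$. Unless stated otherwise, $g_1,\ldots,g_r$ are independent and uniform in $GL(n,q)$. An element of the free group $F$ on $x_1,\ldots,x_r$ also denotes its value at $g=(g_1,\ldots,g_r)$, except that the value of $w$ is written $W$.

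Replacing $w$ by a conjugate does not change the law of $W$, even given the determinants of the $g_a$. Words of length one are exactly uniform. So in Sections \ref{S2}--\ref{S5} we assume that $w=s_1\cdots s_\ell$ is cyclically reduced, is not a proper power, involves all $r$ generators, and has $\ell \geq 2$.

Extend $s_e=x_{a(e)}^{\epsilon_e}$ periodically to all integers $e$. Define $Q_0=1$ and $Q_e=Q_{e-1}s_e$, so that $Q_{p+\ell}=wQ_p$. We regard the integers as the vertices of a line in which the edge $e$ joins $e-1$ to $e$ and has letter $a(e)$. The head and tail of $e$ are $(e^+,e^-)=(e-1,e)$ if $\epsilon_e=1$, and $(e^+,e^-)=(e,e-1)$ if $\epsilon_e=-1$. In both cases
\begin{equation} \label{edge}
Q_{e^-}=Q_{e^+}x_{a(e)}.
\end{equation}
Let $E_a$ be the set of edges in $[1,\ell]$ with letter $a$, and let $m_a=|E_a|$. As $w$ is cyclically reduced, the heads of the edges in $E_a$ are distinct modulo $\ell$, and so are their tails.

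Lemma \ref{stack} is the only place where we use that $w$ is not a proper power. Its first part is from \cite{LW}.

\begin{lemma} \label{stack}
\begin{enumerate}
\item There is a total order $\prec$ on the vertices modulo $\ell$ such that, for edges $e,f$ with the same letter, $e^+ \prec f^+$ if and only if $e^- \prec f^-$.
\item If $Q_p^{-1}Q_{p'}=Q_s^{-1}Q_{s'}$ and $|p-p'| \geq \ell$, then $(p,p')-(s,s')$ is a multiple of $(\ell,\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A free group has a total order invariant under left and right multiplication. The rotations $w_p=Q_p^{-1}wQ_p$ are distinct for distinct $p$ modulo $\ell$, and we order the vertices by them. Part 1 follows from (\ref{edge}), since conjugation preserves the order.

In part 2, the first $\ell$ letters of the two reduced words spell $w_p^{\pm 1}$ and $w_s^{\pm 1}$, the signs being those of $p'-p$ and $s'-s$. Conjugates of $w$ and of $w^{-1}$ lie on opposite sides of $1$ in the order. Hence the signs agree, and $w_p=w_s$.
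\end{proof}

After rotating $w$ we may assume that $0$ is the least vertex. The order will be used through the following observation.

\begin{lemma} \label{path}
Consider a path with end vertices $s,s'$. Suppose that real numbers $d_p$ are attached to its vertices and $d'_f$ to its edges, with $d'_f \leq d_p$ whenever $p$ is an endpoint of $f$. Then for every interior vertex $\bar p$,
\[ \sum_{p \ {\rm interior}} d_p-\sum_f d'_f \geq d_{\bar p}-d_s-d_{s'}. \]
\end{lemma}

\begin{proof}
Bound each $d'_f$ by the number at the endpoint of $f$ farther from $\bar p$.
\end{proof}

Let $t(W)$ be the number of non-constant invariant factors of $W$. It is the maximum of $\dim \ker \phi(W)/\deg \phi$ over irreducible polynomials $\phi$.

\begin{lemma} \label{traj}
\begin{enumerate}
\item For each finite $B \subset F$ there is $\delta>0$ with the following property. If $k \leq \delta n$ and $v_1,\ldots,v_k$ are independent uniform vectors, then the vectors $\gamma v_i$ ($\gamma \in B$, $i \leq k$) are linearly independent with probability $1-o(1)$. The same holds for covectors.
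\item $\E\, t(W)=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A trajectory starts at a new uniform vector and explores a subtree of the Cayley graph of $F$, revealing one value of some $g_a^{\pm 1}$ at each step. It is stopped at its first coincidence, meaning a vector in the span of all vectors revealed before, including those of earlier trajectories. Until then, each step evaluates $g_a^{\pm 1}$ outside the subspace on which it is known, so the result is uniform outside the known image. If the current span has dimension $j$, the chance of a coincidence is therefore at most $q^{j-n}$. Thus if at most $M$ vectors are revealed in all, each trajectory has a coincidence with probability at most $q^{M-n}$, given the earlier ones. Part 1 follows on enlarging $B$ to a ball.

For part 2 let $s \geq 16\ell$, $k=\lfloor s/4\ell \rfloor$, and let $\phi$ be irreducible of degree $d$. Follow $k$ uniform vectors along $w^d$, so that $M=k(\ell d+1) \leq sd/2$. A vector in $\ker \phi(W)$ must produce a coincidence. Hence
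\[ \Pr(\dim \ker \phi(W) \geq sd)\, q^{k(sd-n)} \leq q^{k(M-n)}, \]
and the probability on the left is at most $q^{-2sd}$. Summing over $\phi$ gives $\Pr(t(W) \geq s) \leq 2q^{1-2s}$.
\end{proof}

Call $g$ {\it good} if the sum $\sum_{p=0}^{\ell-1} Q_p^{-1}S$ is direct for every $W$-invariant $S \subset V$ of dimension at most $n/(2\ell^2)$, and $\sum_{p=0}^{\ell-1} SQ_p$ is direct for every such $S \subset V^*$.

\begin{lemma} \label{good}
The tuple $g$ is good with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Replacing each $g_a$ by its inverse transpose exchanges the two conditions, so we treat the first. Let $S$ be invariant of dimension $d$, and put $S_p=Q_p^{-1}S$. This depends only on $p$ modulo $\ell$, and $g_{a(e)}S_{e^-}=S_{e^+}$. Set
\[ k=\ell d-\dim \sum_p S_p, \qquad D_a=\dim \sum_{e \in E_a} S_{e^-}. \]
Let $d_p=\dim (S_p \cap \sum_{p' \prec p} S_{p'})$. Let $d'_f=\dim (S_{f^+} \cap \sum S_{e^+})$, the sum being over edges $e$ with the letter of $f$ and $e^+ \prec f^+$. By Lemma \ref{stack}, $d'_f$ is unchanged if tails are used in place of heads. So Lemma \ref{path} applies to the path $[0,\ell]$. Here $d_0=d_\ell=0$, $\sum d_p=k$ and $\sum d'_f=\ell d-\sum D_a$. Choosing $\bar p$ to maximize $d_p$ gives
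\begin{equation} \label{euler}
\sum_a D_a \geq \ell d-k+k/\ell.
\end{equation}

Now we count. Write an ordered basis of $S$ as an $n \times d$ matrix $v$, and let $Wv=vB$ with $B \in GL(d,q)$. The $\ell d$ columns of $Q_p^{-1}v$ ($0 \leq p<\ell$) have a $k$ dimensional space of linear relations. There are at most $q^{k\ell d}q^{n(\ell d-k)}$ lists of vectors with this property. The list and $B$ prescribe $g_a$ on a subspace of dimension $D_a$, and $g_a$ complies with probability at most $4q^{-nD_a}$. The number of choices of $B$ equals the number of bases of $S$. By (\ref{euler}), the expected number of $S$ with given $d \leq n/(2\ell^2)$ and $k$ is at most
\[ 4^r q^{k\ell d-nk/\ell} \leq 4^r q^{-nk/(2\ell)}. \]
Sum over $d$ and $k \geq 1$.
\end{proof}

\section{Probes and an Entropy Estimate} \label{S3}

Logarithms and Shannon entropies are taken to base $q$. If $X$ takes values in a specified finite set $\Omega$, its deficiency given $Y$ is
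\[ D(X \mid Y)=\log |\Omega|-H(X \mid Y). \]
Deficiency is non-negative, satisfies the chain rule, and can only grow under further conditioning.

{\bf Definition:} The {\it vector $a$-probe} defined by $u \in V$ is $(Q_{f^+}u)_{f \in E_a} \in V^{m_a}$. The {\it covector $a$-probe} defined by $\xi \in V^*$ is $(\xi Q_{e^+}^{-1})_{e \in E_a}$. A probe is {\it random} if $u$ or $\xi$ is uniform and independent of everything else.

By (\ref{edge}), using tails in place of heads does not change the joint law of $g$ and a random probe. Passing to inverse transposes exchanges vector and covector probes; we call this duality.

Probes satisfy some unavoidable equations. From $W$, a covector $b$-probe and a vector $a$-probe one can compute $\xi Q_{e^+}^{-1}Q_{f^+}u$ for all integers $e,f$ with letters $b,a$. Consider such pairs $(e,f)$ modulo $(\ell,\ell)$, and call two pairs equivalent if they give the same element $Q_{e^+}^{-1}Q_{f^+}$ of $F$. Equivalent pairs give equal scalars, and we call these the {\it forced equations}. By Lemma \ref{stack}, a class with more than one member consists of pairs with $|e^+-f^+|<\ell$. So the number
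\[ \kappa_{ba}=\sum_{\rm classes} (\mbox{size of class}-1) \]
of forced equations is finite. Clearly $\kappa_{ab}=\kappa_{ba}$. Put $\kappa=\sum_{a,b}\kappa_{ba}$.

Let $\B=\B(n,K)$ consist of $W$ together with $K$ random vector $a$-probes and $K$ random covector $a$-probes for each letter $a$. It takes values in $GL(n,q) \times V^{\ell K} \times (V^*)^{\ell K}$. Write $\Delta(n,K)=D(\B)$. Theorem \ref{entropy} says that the forced equations account for nearly all of this deficiency.

\begin{theorem} \label{entropy}
For all sufficiently small fixed $\delta>0$ and $K=\lfloor \delta n \rfloor$,
\[ \Delta(n,K) \leq \kappa K^2+O(n). \]
\end{theorem}

The proof requires two lemmas. Let $u$ be a further independent uniform vector, put $Y_p=Q_pu$, and define
\[ \sigma=D(Y_0,\ldots,Y_{\ell-1} \mid \B), \qquad \sigma_a=D((Y_{f^+})_{f \in E_a} \mid \B), \]
\[ \chi=\sigma-\sum_a \sigma_a-(\ell-r)K. \]

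\begin{lemma} \label{order}
There is $\delta_1>0$ such that for $K \leq \delta_1 n$,
\[ \sum_a \sigma_a \leq \kappa K+3\ell \chi+o(1). \]
\end{lemma}

\begin{proof}
All entropies in this proof are conditional on $\B$. In particular $Y_p$ and $Y_{p+\ell}=WY_p$ carry the same information.

Let $\xi_{b,1},\ldots,\xi_{b,K}$ define the covector $b$-probes in $\B$. For an edge $e$ and a vertex $p$ put
\[ \theta(e,p)=(\xi_{a(e),i}\,Q_{e^+}^{-1}Y_p)_{i \leq K} \in F_q^K. \]
This is a function of $\B$ and $Y_p$. It depends on $(e,p)$ only through the {\it label} $(a(e),Q_{e^+}^{-1}Q_p)$. For a set $I$ of edges write $\theta(I,p)=(\theta(e,p))_{e \in I}$. We use two facts.

\begin{description}
\item[(a)] A fixed finite family of $\theta$'s with $j$ distinct labels has entropy between $jK-o(1)$ and $jK$. Indeed, by Lemma \ref{traj} the corresponding $jK$ linear forms in $u$ are independent with probability $1-o(1)$.
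\item[(b)] An entropy involving only the variables $Y_{f^+}$ and $\theta(e,f^+)$, for edges $f$ with one letter $a$, is unchanged when every $f^+$ is replaced by $f^-$. To see this replace $u$ by $g_au$.
\end{description}

Let $p^*$ be the greatest vertex for $\prec$, with $0<p^*<\ell$.

{\it Step 1.} We show that for every finite set $I \supset [1,\ell]$ of edges,
\begin{equation} \label{last}
H\bigl(Y_{p^*} \mid \theta(I,p^*),\ (Y_p)_{p \not\equiv p^*}\bigr) \geq n-K|I|-\chi.
\end{equation}

Reveal $Y_p$ in stages: first the $\theta(e,p)$ for $e \in I$ in increasing order, and then $Y_p$ itself. For $0 \leq p \leq \ell$ and $e \in I$ put
\begin{align*}
d_p(e) &= K-H\bigl(\theta(e,p) \mid \mbox{earlier stages},\ (Y_{p'})_{p' \prec p}\bigr),\\
d_p(*) &= n-K|I|-H\bigl(Y_p \mid \theta(I,p),\ (Y_{p'})_{p' \prec p}\bigr).
\end{align*}
For an edge $f \in [1,\ell]$ define $d'_f(e)$ and $d'_f(*)$ by the same formulas with $p=f^+$, but with $p' \prec p$ running only over heads of edges having the letter of $f$. By (b) and Lemma \ref{stack} one may use tails instead. Hence at each stage $d'_f \leq d_p$ for both endpoints $p$ of $f$.

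Summed over all stages, $\sum_{0<p<\ell}d_p$ gives $\sigma$ and $\sum_f d'_f$ gives $\sum_a \sigma_a$. Also $d_0$ and $d_\ell$ each sum to $0$, since $Y_0$ is uniform. Apply Lemma \ref{path} at each stage, choosing $\bar p$ as follows.

There are $\ell-r$ edges $e \in [1,\ell]$ whose head is not least among heads of edges with the same letter. For such $e$ take $\bar p=e^+$, which is interior. Then $\theta(e,e^+)$ has label $(a(e),1)$, so it is determined by an earlier $Y_{p'}$, and $d_{\bar p}(e)=K$. For the other $e \in I$ take any interior $\bar p$ and use $d_{\bar p}(e) \geq 0$. At the last stage take $\bar p=p^*$. Adding up gives
\[ \sigma-\sum_a \sigma_a \geq (\ell-r)K+d_{p^*}(*), \]
which is (\ref{last}).

{\it Step 2.} Now use the reverse order, and the path $[p^*,p^*+\ell]$, whose ends come first in that order. Fix $I=[-2\ell,4\ell]$ and put $N=n-K|I|$. Let $\Theta$ consist of the $\theta(I,p)$ for all $\ell+1$ vertices $p$ of the path. Let $\Theta_a$ consist of the $\theta(I,f^+)$ for the edges $f$ of the path with letter $a$. For interior vertices $p$ and edges $f$ of the path, define
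\begin{align*}
d_p &= N-H\bigl(Y_p \mid \Theta,\ (Y_{p'})_{p' \succ p}\bigr),\\
d'_f &= N-H\bigl(Y_{f^+} \mid \Theta_{a(f)},\ (Y_{e^+})_{a(e)=a(f),\, e^+ \succ f^+}\bigr).
\end{align*}
As before, $d'_f \leq d_p$ when $p$ is an interior endpoint of $f$.

Suppose that an endpoint $p$ of $f$ is an end of the path. Compute $d'_f$ with heads if $p=f^+$ and with tails if $p=f^-$. The conditioning then consists of $\theta(I,p)$ and of functions of the $Y_{p'}$ with $p' \not\equiv p^*$. Since $\theta(I,p^*+\ell)=\theta(I-\ell,p^*)$, inequality (\ref{last}) for $I$ or $I-\ell$ gives $d'_f \leq \chi$. So Lemma \ref{path} applies with the number $\chi$ at both ends. For every interior $\bar p$ we get
\begin{equation} \label{back}
\sum_{p \ {\rm interior}} d_p-\sum_f d'_f \geq d_{\bar p}-2\chi.
\end{equation}

Let $n_0$ be the number of labels in $\Theta$, and let $n_1$ be the sum over $a$ of the numbers of labels in $\Theta_a$. These count the vertices and edges of a graph, obtained by mapping one copy of our path for each $e \in I$ into $r$ disjoint Cayley graphs of $F$. The copies for $e$ and $e+\ell$ meet. If $e$ is an edge of the path, its copy passes through $(a(e),1)$. Hence the graph has at most $r$ components, and $n_0-n_1 \leq r$.

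Next, $\Theta$ contains $\theta(I \cup (I-\ell),p^*)$, which has $|I|+\ell$ distinct labels. Since $Y_{p^*}$ is uniform, (a) gives $H(Y_{p^*} \mid \Theta) \leq N-\ell K+o(1)$. Revealing $\Theta$ or $\Theta_a$ first, the chain rule and (a) now yield
\begin{align}
\ell n-\sigma &\leq n_0K+(N-\ell K)+\sum_{p \ {\rm interior}}(N-d_p)+o(1), \nonumber \\
\ell n-\sum_a \sigma_a &\geq n_1K+\sum_f (N-d'_f)-o(1). \label{edges}
\end{align}
Subtracting shows that the left side of (\ref{back}) is at most $\chi+o(1)$. Thus $d_p \leq 3\chi+o(1)$ for every interior $p$. Every edge has an interior endpoint, so $d'_f \leq 3\chi+o(1)$ for all $f$. By (\ref{edges}),
\[ \sum_a \sigma_a \leq (\ell|I|-n_1)K+3\ell\chi+o(1). \]
Finally $\ell|I|$ counts pairs $(e,f)$ which are distinct modulo $(\ell,\ell)$, and $n_1$ counts their equivalence classes. So $\ell|I|-n_1 \leq \kappa$.
\end{proof}

The second lemma bounds $\chi$ from above by passing to dimension $n-1$.

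\begin{lemma} \label{cavity}
For $K \leq n$,
\[ 2\sigma \leq 2(\ell-r)K+\Delta(n-1,K+1)-\Delta(n,K)+O(1). \]
\end{lemma}

\begin{proof}
In this proof covector probes are formed with tails. Choose $(g,u,\xi)$ uniformly among the triples with $\xi u=1$ and $\xi g_au \neq 0$ for all $a$. The vectors and covectors defining the probes of $\B$ remain independent and uniform. Let $\B^+$ consist of $\B$ together with $Q_pu$ and $\xi Q_p^{-1}$ for $0 \leq p<\ell$.

Whenever $u,g_1u,\ldots,g_ru$ are linearly independent, the number of admissible $\xi$ is exactly $q^{n-r-1}(q-1)^r$, and it is always at most $q^{n-1}$. So $(g,u)$ is within $o(1)$ of uniform in total variation, and so is $(g,\xi)$. Our variables take $q^{O(n^2)}$ values, so such a change of law alters entropies by $o(1)$. Subadditivity and duality give
\begin{equation} \label{upper}
H(\B^+) \leq H(\B(n,K))+2(\ell n-\sigma)+o(1),
\end{equation}
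where $\B(n,K)$ has its original law.

To compute $H(\B^+)$ we change basis separately at each vertex. Let $y_p$, for $p$ modulo $\ell$, be independent and uniform in $GL(n,q)$. Let $\tilde \B$ be the list, over $1 \leq e \leq \ell$, of
\[ y_{e^+}\,g_{a(e)}\,y_{e^-}^{-1}, \qquad y_{e^+}v, \qquad \eta\, y_{e^-}^{-1}, \]
where $v$ and $\eta$ run over the vectors and covectors defining the $a(e)$-probes. Form $\tilde \B^+$ by adding all $y_pu$ and $\xi y_p^{-1}$.

Multiplying the matrices along the word shows that $\tilde \B$ is equivalent to the conjugate of $\B$ by $y_0$, together with the matrices $y_0Q_py_p^{-1}$ for $0<p<\ell$. These last are uniform and independent of each other and of the rest. The same holds for $\tilde \B^+$. Both laws of $(g,u,\xi)$ are conjugation invariant, so each tilde adds $(\ell-1)\log|GL(n,q)|$ to the entropy. In particular
\begin{equation} \label{tilde}
H(\tilde \B(n,K))=\ell \log|GL(n,q)|+2\ell Kn-\Delta(n,K).
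\end{equation}

In computing the law of $\tilde \B^+$ we may absorb a change of basis into the $y_p$. We may thus take $u$ and $\xi$ to be the first coordinate vector and covector. Then the $g_a$ are independent and uniform among invertible matrices
\[ g_a=\begin{pmatrix} \alpha_a & \rho_a \\ c_a & B_a \end{pmatrix}, \qquad \alpha_a \neq 0. \]
The quantities $\alpha_a$, $c_a$, $\rho_a$ and $g'_a=B_a-c_a\alpha_a^{-1}\rho_a$ are independent and uniform, with $g'_a \in GL(n-1,q)$.

The pairs $(y_pu,\xi y_p^{-1})$ have total entropy $\ell \log (|GL(n,q)|/|GL(n-1,q)|)$. Given them, each $y_p$ is a known matrix times ${\rm diag}(1,y'_p)$, with $y'_p$ uniform in $GL(n-1,q)$. The remaining information in $\tilde \B^+$ then splits into three independent parts:
\begin{enumerate}
\item the scalars $\alpha_a$;
\item the first coordinates of the $2rK$ vectors and covectors defining the probes;
\item a copy of $\tilde \B(n-1,K+1)$ for the matrices $g'_a$.
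\end{enumerate}
In the third part, the old probes are defined by the last $n-1$ coordinates of the old vectors and covectors, and the new probes are defined by $c_a$ and $\rho_a$. Using (\ref{tilde}) in both dimensions, we find
\[ H(\tilde \B^+)-H(\tilde \B(n,K))=2\ell n-2(\ell-r)K-\Delta(n-1,K+1)+\Delta(n,K)+O(1). \]
Comparison with (\ref{upper}) proves the lemma.
\end{proof}

\begin{proof} (Of Theorem \ref{entropy})
One obtains $\B(n,K)$ from $\B(n,K-1)$ by adding $2r$ probes. Given the preceding ones, each has deficiency at most that of a new probe of its kind given all of $\B(n,K)$. By duality,
\[ \Delta(n,K)-\Delta(n,K-1) \leq 2\sum_a \sigma_a. \]
Put $c=1/(3\ell)$. Lemma \ref{order} says that $\sigma-(\ell-r)K \geq (1+c)\sum \sigma_a-c\kappa K-o(1)$. With Lemma \ref{cavity} this gives, for $1 \leq K \leq \delta_1n$,
\[ \Delta(n-1,K+1)-\Delta(n,K) \geq (1+c)\bigl(\Delta(n,K)-\Delta(n,K-1)\bigr)-2c\kappa K-O(1). \]
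Write $X(n,K)=\Delta(n,K)-\kappa K^2$. The terms linear in $K$ cancel, leaving
\begin{equation} \label{walk}
X(n,K) \leq \frac{1}{2+c}\,X(n-1,K+1)+\frac{1+c}{2+c}\,X(n,K-1)+O(1).
\end{equation}

View the two coefficients as transition probabilities of a random walk on pairs $(n,K)$. Its second coordinate has drift $-c/(2+c)$. Start at $K=\lfloor \delta n \rfloor$, and stop when the second coordinate is $0$ or after $\lceil 2K(2+c)/c \rceil$ steps. If $\delta$ is small, the walk stays where (\ref{walk}) is valid. By Chebyshev's inequality it fails to reach $0$ with probability $O(1/n)$, and in that case we use $X=O(n^2)$. Therefore
\[ X(n,K) \leq \max_{n/2 \leq n' \leq n}\Delta(n',0)+O(n). \]
Since $W$ is uniform given its conjugacy class, $\Delta(n,0)$ is at most the expected logarithm of the order of its centralizer. The algebra of matrices commuting with $W$ has dimension at most $n\,t(W)$. So $\Delta(n,0)=O(n)$ by Lemma \ref{traj}.
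\end{proof}

\section{The Distribution of a Pair of Probes} \label{S4}

Fix one letter $a$, and write $m=m_a$ and $\kappa_0=\kappa_{aa}$. Let $U=(u_f)_{f \in E_a}$ and $\Xi=(\xi_e)_{e \in E_a}$ be a random vector $a$-probe and a random covector $a$-probe. Let ${\bf d}=(\det g_1,\ldots,\det g_r)$.

Let ${\cal C}$ be the set of triples $(W,U,\Xi)$ satisfying the forced equations. These are $\kappa_0$ independent linear equations among the scalars
\begin{equation} \label{short}
\xi_eu_e \quad (e \in E_a), \qquad \xi_eW^ju_f \quad (e \neq f \mbox{ in } E_a,\ |j| \leq 1),
\end{equation}
because only pairs whose heads are less than $\ell$ apart are involved. Theorem \ref{probe} shows that, given $W$ and ${\bf d}$, the probes are nearly uniform subject to these equations.

\begin{theorem} \label{probe}
Summing over all values of $W,{\bf d},U,\Xi$,
\[ \sum \Bigl| \Pr(W,{\bf d},U,\Xi)-\Pr(W,{\bf d})\,q^{\kappa_0-2mn}\,1_{\cal C}(W,U,\Xi) \Bigr|=O(n^{-1/8}). \]
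\end{theorem}

\begin{proof}
We first choose a conditioning under which new probes are nearly independent, and then apply Fourier analysis.

{\it Step 1.} Consider a collection containing $W$ and $k_b \leq \delta n$ covector $b$-probes for each $b$. A new vector $a'$-probe satisfies $\sum_b \kappa_{ba'}k_b$ linear equations determined by the collection. By Lemma \ref{traj} these are independent with probability $1-o(1)$. So its conditional deficiency is at least $\sum_b \kappa_{ba'}k_b-o(1)$. The dual statement holds too.

Let $U_1,U_2,\ldots$ and $\Xi_1,\Xi_2,\ldots$ be random $a$-probes, and put
\[ \Delta_{ij}=D(U_1,\ldots,U_i,\Xi_1,\ldots,\Xi_j \mid W,{\bf d}). \]
Complete these probes one at a time to $\B(n,\lfloor \delta n \rfloor)$. Theorem \ref{entropy} and the preceding lower bound give the upper bound in
\begin{equation} \label{two}
\kappa_0ij-o(1) \leq \Delta_{ij} \leq \kappa_0ij+O(n) \qquad (i,j \leq \lfloor \delta n \rfloor),
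\end{equation}
since conditioning on ${\bf d}$ costs $O(1)$. The lower bound follows by adding $U_1,\ldots,U_i$ last.

From now on $K=\lfloor n^{3/4} \rfloor$. Let $Z_{ij}=(W,{\bf d},U_1,\ldots,U_i,\Xi_1,\ldots,\Xi_j)$ and $\sigma_{ij}=D(U_{i+1} \mid Z_{ij})=\Delta_{i+1,j}-\Delta_{ij}$. By exchangeability,
\[ \sigma_{i+1,j}-\sigma_{ij}=I(U_{i+1};U_{i+2} \mid Z_{ij}) \geq 0. \]
Hence (\ref{two}) gives, for $j \leq K$,
\[ \kappa_0j-o(1) \leq \sigma_{0j} \leq \sigma_{Kj} \leq \frac{\Delta_{2K,j}-\Delta_{Kj}}{K} \leq \kappa_0j+O(n/K). \]
Also
\[ \sum_{0 \leq i,j<K} I(U_{i+1};\Xi_{j+1} \mid Z_{ij})=\Delta_{KK}-\Delta_{K0}-\Delta_{0K} \leq \kappa_0K^2+O(n). \]
Choose $i,j$ uniformly in $\{0,\ldots,K-1\}$ and let $Z=(i,j,Z_{ij})$. If $U,U',\Xi$ are new random probes, we have shown that
\begin{equation} \label{pin}
D(U \mid Z)=O(K), \quad I(U;U' \mid Z)=O(n^{-1/2}), \quad I(U;\Xi \mid Z) \leq \kappa_0+O(n^{-1/2}).
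\end{equation}
The duals of the first two estimates also hold.

{\it Step 2.} Let $\nu$ and $\nu^*$ be the conditional laws of $U$ and $\Xi$ given $Z$, and put $\pi=\nu \otimes \nu^*$. Let $\Phi(W,{\bf d},U,\Xi)$ be invariant under simultaneous conjugation, with $|\Phi| \leq 1$. Write $\bar \Phi$ for its average over all $(U,\Xi) \in V^m \times (V^*)^m$. We claim that
\begin{equation} \label{fourier}
\E\,|\pi(\Phi)-\bar \Phi|=O(n^{-1/4}).
\end{equation}

The sum $U+U'$ is again a random probe, so it has conditional law $\nu$. By (\ref{pin}) and Pinsker's inequality, $\E\|\nu-\nu*\nu\|_1=O(n^{-1/4})$. The same bound follows for $\nu-\nu*\nu*\nu$.

Put $L=n/(16\ell^3)$, and let $\nu_1$ be the restriction of $\nu$ to the points of mass at most $q^{L-mn}$. The variable $\log (q^{mn}\nu(U))$ has mean $O(K)$, and its negative part has mean $O(1)$. So the expected mass removed is $O(K/L)=O(n^{-1/4})$. Let
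\[ \nu_0(\cdot)=\Pr(U \in \cdot\,,\ g \mbox{ is good} \mid Z), \]
which by Lemma \ref{good} has expected mass $1-o(1)$. Define $\nu_0^*,\nu_1^*$ dually. It suffices to prove (\ref{fourier}) with $\pi$ replaced by
\[ \lambda=(\nu_0*\nu_1*\nu_1) \otimes (\nu_0^**\nu_1^**\nu_1^*). \]
Parseval's identity gives $\sum |\hat \lambda| \leq q^{2L}$, where $\hat\lambda$ denotes the integral of a character against $\lambda$.

Characters are indexed by pairs $(\eta,z)$ with $\eta \in (V^*)^m$ and $z \in V^m$. Call such a pair small if the components of $\eta$, and likewise those of $z$, lie in a $W$-invariant subspace of dimension at most $n/(2\ell^2)$. Given $g$, the probe $U$ is uniform on a subspace, and so
\[ \hat \nu_0(\eta)=\Pr\Bigl(\sum_{f \in E_a} \eta_fQ_{f^+}=0,\ g \mbox{ is good} \Bigm| Z\Bigr). \]
By the definition of good, and duality, $\hat \lambda$ vanishes at all non-zero small pairs.

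If $(\eta,z)$ is not small, one of its components has a minimal polynomial $h$ for $W$ of degree at least $n/(2\ell^3)$. The orbit of that component under the units of $F_q[W]$ has size
\[ |(F_q[x]/h)^*| \geq q^{\deg h}\prod_{\deg \phi \leq n}(1-q^{-\deg \phi}) \geq c\,q^{n/(2\ell^3)}/n^2. \]
Here the product is over monic irreducibles, of which there are at most $q^d/d$ of degree $d$. The Fourier coefficients of $\Phi$ are constant on orbits, and their squared moduli sum to at most $1$. Hence $|\hat \Phi(\eta,z)|=O(n\,q^{-n/(4\ell^3)})$. All pairs that are not small thus contribute $O(n\,q^{2L-n/(4\ell^3)})=o(1)$ to $\lambda(\Phi)$. The zero pair contributes $\bar \Phi$ times the mass of $\lambda$. This proves (\ref{fourier}).

{\it Step 3.} A non-zero linear combination of the scalars (\ref{short}) is a bilinear form in $(U,\Xi)$. One of its blocks is $W^{-1}h(W)$ for a non-zero polynomial $h$ of degree at most $2$, so its rank is at least $n-2t(W)$. Expanding $1_{\cal C}$ in characters gives
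\[ |\overline{1_{\cal C}}-q^{-\kappa_0}| \leq q^{2t(W)-n}. \]
By Lemma \ref{traj}, $t(W) \leq n/4$ except with probability $O(1/n)$. So (\ref{fourier}) gives
\begin{equation} \label{mass}
\E\,|\pi({\cal C})-q^{-\kappa_0}|=O(n^{-1/4}).
\end{equation}

Let $\pi'$ be the conditional law of $(U,\Xi)$ given $Z$. It has marginals $\nu,\nu^*$ and is supported on ${\cal C}$. Its expected relative entropy with respect to $\pi(\cdot \mid {\cal C})$ is therefore
\[ I(U;\Xi \mid Z)+\E \log \pi({\cal C}) \leq I(U;\Xi \mid Z)+\log \E\,\pi({\cal C})=O(n^{-1/4}), \]
by (\ref{pin}) and (\ref{mass}). Pinsker's inequality and (\ref{mass}) give $\E\|\pi'-q^{\kappa_0}1_{\cal C}\,\pi\|_1=O(n^{-1/8})$. Applying (\ref{fourier}) to $\Phi 1_{\cal C}$, we conclude that
\[ \E\,\Phi(W,{\bf d},U,\Xi)=q^{\kappa_0}\,\E\,\overline{\Phi 1_{\cal C}}+O(n^{-1/8}), \]
uniformly over invariant $\Phi$ with $|\Phi| \leq 1$. The sign of the difference in the statement of the theorem is such a function.
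\end{proof}

\section{Random Transvections} \label{S5}

We can now prove the main theorem. The one substantial result quoted is Gluck's bound \cite{Gl}, in the following case. If $n \geq 3$, $\psi$ is a non-trivial irreducible character of $SL(n,q)$, and $\tau$ is a transvection, then $|\psi(\tau)| \leq \frac{19}{20}\psi(1)$.

\begin{lemma} \label{gap}
Let $n \geq 3$. Let $X$ be uniform in a coset of $SL(n,q)$ in $GL(n,q)$, and let $\tau$ be an independent uniform transvection. For every real function $f$ on the coset,
\[ \E\,|f(X)-\E f(X)| \leq 20\,\E\,|f(X)-f(\tau X)|. \]
\end{lemma}

\begin{proof}
The transvections form one conjugacy class of $SL(n,q)$, closed under inversion. So the walk $X \mapsto \tau X$ is reversible with eigenvalues $\psi(\tau)/\psi(1)$, and its spectral gap is at least $1/20$. If $X'$ is an independent copy of $X$, then
\[ \E\,(f(X)-f(X'))^2 \leq 20\,\E\,(f(X)-f(\tau X))^2. \]
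For indicator functions the squares are absolute values. Integrating over the level sets of $f$ gives the inequality with absolute values for all $f$. Now average over $X'$ inside the absolute value.
\end{proof}

\begin{theorem} \label{main}
Let $w \neq 1$ be an element of the free group of rank $r$ which is not a proper power, and let $q$ be a prime power. There is a constant $C=C(w,q)$ with the following property. Let $n \geq 1$ and $d_1,\ldots,d_r \in F_q^*$, and let $g_1,\ldots,g_r$ be independent, with $g_a$ uniform among the elements of $GL(n,q)$ of determinant $d_a$. Then the total variation distance between the law of $w(g_1,\ldots,g_r)$ and the uniform law on the matrices of determinant $w(d_1,\ldots,d_r)$ is at most $Cn^{-1/8}$.
\end{theorem}

\begin{proof}
We may make the reductions of Section \ref{S2} and assume that $n$ is large. Keep the notation of Section \ref{S4}, with the $g_a$ uniform in $GL(n,q)$. Fix a value of ${\bf d}$ and write $P(W)=\Pr(W,{\bf d})$.

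Let ${\cal E} \subset {\cal C}$ be the set of triples $(W,U,\Xi)$ for which all the scalars (\ref{short}) vanish. For such a triple put
\[ N=N(U,\Xi)=\sum_{e \in E_a}\epsilon_e\,u_e\xi_e. \]
Then $Nu_f=0$, $\xi_eN=0$ and $N^2=0$. It follows that replacing $W$ by $(1 \pm N)W$ preserves the scalars (\ref{short}), and so preserves ${\cal E}$.

Suppose that $(g,u,\xi)$ gives rise to a triple in ${\cal E}$. Then $\xi u=0$, so $\tau=1+u\xi$ has determinant $1$. Replace $g_a$ by $\tau g_a$. This inserts $\tau^{\epsilon_e}$ into the word at the vertex $e^+$ for each $e \in E_a$. Thus $W$ becomes
\[ \prod_{e \in E_a}\bigl(Q_{e^+}\tau^{\epsilon_e}Q_{e^+}^{-1}\bigr)\,W=\prod_{e \in E_a}(1+\epsilon_eu_e\xi_e)\,W=(1+N)W. \]
Each $Q_p$ with $0 \leq p \leq \ell$ is multiplied on the left by a part of this product, which fixes every $u_f$ and $\xi_e$. So the probes are unchanged. Using $\tau^{-1}$ undoes the operation. Hence on ${\cal E}$ we have the exact symmetry
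\[ \Pr(W,{\bf d},U,\Xi)=\Pr((1+N)W,{\bf d},U,\Xi). \]
Theorem \ref{probe} now implies that
\begin{equation} \label{many}
\sum_{(W,U,\Xi) \in {\cal E}}|P(W)-P((1+N)W)|=O(n^{-1/8}q^{2mn}).
\end{equation}

Next we pass from $1+N$ to a single transvection. Take any $X \in GL(n,q)$, $v \in V$ and $\zeta \in V^*$ with $\zeta v=0$. Fix $e_0 \in E_a$ and put $u_{e_0}=v$. Choose the other $u_f$ subject to $\zeta X^ju_f=0$ for $|j| \leq 1$. Then choose all $\xi_e$ subject to $\xi_eX^ju_f=0$ for all $f$ and $|j| \leq 1$. These conditions are linear and homogeneous, so there are at least $q^{(2m-1)n-3m-3m^2}$ choices.

Let $\Xi'$ be $\Xi$ with $\xi_{e_0}$ replaced by $\xi_{e_0}+\epsilon_{e_0}\zeta$. Put $N=N(U,\Xi)$, $N'=N(U,\Xi')=N+v\zeta$, and $W=(1-N)X$. Since $\zeta N=0$, both $(W,U,\Xi)$ and $(W,U,\Xi')$ lie in ${\cal E}$, and
\[ (1+N)W=X, \qquad (1+N')W=(1+v\zeta)X. \]
Thus $|P(X)-P((1+v\zeta)X)|$ is at most the sum of two terms of (\ref{many}). Either of the two triples, together with $\zeta$, determines all the choices made. So each term of (\ref{many}) is used at most $2q^n$ times, and
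\[ \sum_X \sum_{\zeta v=0}|P(X)-P((1+v\zeta)X)|=O(n^{-1/8}q^{2n}). \]

There are at least $cq^{2n}$ transvections, each of the form $1+v\zeta$. Therefore $\sum_X \E_\tau|P(X)-P(\tau X)|=O(n^{-1/8})$. By Lemma \ref{gap}, $P$ is within $O(n^{-1/8})$ in $\ell^1$ of a constant on the coset which supports it. Dividing by $\Pr({\bf d})=(q-1)^{-r}$ completes the proof.
\end{proof}

{\bf Remarks:}
\begin{enumerate}
\item Taking all $d_a=1$ and passing to the quotient shows that $w$ is almost uniform for the simple groups $PSL(n,q)$, with $q$ fixed. In particular all but a proportion $O(n^{-1/8})$ of their elements are values of $w$.
\item Every non-trivial word is $v^k$ for some $v$ which is not a proper power. By Theorem \ref{main}, its law on $SL(n,q)$ is within $O(n^{-1/8})$ of the law of the $k$th power of a uniform element. So asymptotically the law of a word depends only on $k$.
\item The constant depends on $q$, and we do not expect the exponent $1/8$ to be sharp. The other classical groups are not treated here.
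\end{enumerate}

\section{Applications to Affine Groups and Cycle Indices} \label{S6}

As in \cite{F1}, $P(n,q)$ is the subgroup of $GL(n+1,q)$ stabilizing the line spanned by the first coordinate vector, and $A(n,q)$ is the subgroup fixing that vector. Thus $P(n,q)$ is the direct product of $A(n,q)$ and the scalars. Also $A(n,q)$ is isomorphic to the group of maps $v \mapsto gv+b$ of $V$ with $g \in GL(n,q)$.

In this section $w \neq 1$ is not a proper power, and $k$ is the greatest common divisor of $q-1$ and the exponent sums of the generators in $w$.

\begin{theorem} \label{affine}
The value of $w$ at independent uniform elements of $GL(n,q)$ or $A(n,q)$ is within $O(n^{-1/8})$ in total variation of a uniform element of the subgroup on which the determinant is a $k$th power. If $k=1$, then $w$ is almost uniform for each of the families $GL(n,q)$, $A(n,q)$ and $P(n,q)$, with error $O(n^{-1/8})$.
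\end{theorem}

\begin{proof}
The determinant of $W$ is uniform among the $k$th powers in $F_q^*$. So the assertion for $GL(n,q)$ follows from Theorem \ref{main}.

For $A(n,q)$ we may again make the reductions of Section \ref{S2}. Evaluating $w$ at the maps $v \mapsto g_av+b_a$ gives the map with linear part $W$ and translation part
\[ b=\sum_a \Bigl(\sum_{e \in E_a}\epsilon_eQ_{e^+}\Bigr)b_a. \]
Conjugating by an independent uniform translation $z$ does not change the law, and replaces $b$ by $b+(1-W)z$. Given $g$, this vector is uniform on a subspace of $V$. A non-zero covector $\eta$ annihilating the subspace would satisfy
\[ \eta W=\eta, \qquad \sum_{e \in E_a}\epsilon_e\,\eta\,Q_{e^+}=0. \]
This is impossible when $g$ is good. By Lemma \ref{good}, outside an event of probability $o(1)$ the translation part is exactly uniform given $g$. This proves the assertion for $A(n,q)$.

For $P(n,q)$ use the direct product decomposition, noting that $w$ is exactly uniform on $F_q^*$ when $k=1$.
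\end{proof}

It follows that when $k=1$, every limiting distribution obtained from the cycle indices of these groups holds for the values of $w$. The condition $k=1$ is automatic for $q=2$. We record the consequences of the calculations in \cite{F1}.

\begin{cor}
Suppose that $k=1$, and let $\alpha$ be the value of $w$ at independent uniform elements of $A(n,q)$. As $n \rightarrow \infty$ the following hold.
\begin{enumerate}
\item The partitions $\lambda_\phi(\alpha)$ in the rational canonical form, for finitely many monic irreducible $\phi \neq z$, become independent. The law of $\lambda_{z-1}$ tends to the measure $N_{1,q}$ of \cite{F1}, and the others tend to the measures $M_{1,q^{\deg \phi}}$.
\item The chance that $\alpha$ is separable tends to $(1-1/q)^2$.
\item The chance that $\alpha$ is cyclic tends to
\[ \frac{1-1/q}{1-1/q+1/q^2}\cdot\frac{1-1/q^5}{1+1/q^3}. \]
\item The chance that $\alpha$ is semisimple tends to the product obtained in \cite{F1} from the two Rogers-Ramanujan identities.
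\end{enumerate}
\end{cor}

The same transfer applies to $GL(n,q)$ when $k=1$. It gives the separable, cyclic and semisimple limits of \cite{F2}, \cite{W}. It also gives the results of \cite{HS} on the large irreducible factors of the characteristic polynomial, and the central limit theorem of \cite{GoS} for the number of factors.

\end{document}
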